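\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Def}[equation]{Definition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\na}{\nabla}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{Nodal sets on Alexandrov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the lower bound in Yau's nodal set conjecture on compact Alexandrov spaces of every dimension $n$: for large $\lambda$, the nodal set of an eigenfunction has measure at least $c_n\cH^n(X)\sqrt\lambda$. We also show that nodal sets in Alexandrov spaces are $(n-1)$-rectifiable, and that strong unique continuation holds at all interior points outside a set of dimension at most $n-2$. Away from the strongly singular points we bound the nodal measure by a power of $\lambda$. The estimates are uniform under a lower curvature bound, a diameter bound and a lower volume bound.
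\end{abstract}

\maketitle

\section{introduction}

This paper is about the zero sets of solutions of
\begin{equation}\label{eq}
\Delta u+\lambda u=0,\qquad\lambda\ge0,
\end{equation}
on spaces with curvature bounded below. Throughout, $X$ is an Alexandrov space of dimension $n\ge2$ and curvature at least $-1$, with the measure $\cH^n$. It is an $\RCD(1-n,n)$ space \cite{P2,ZZ1}.

\begin{Def}
A solution of \eqref{eq} on an open set $\Omega\subset X$ is a function $u\in W^{1,2}_{loc}(\Omega)$ such that $\int\langle\na u,\na\phi\rangle=\lambda\int u\phi$ for all Lipschitz $\phi$ compactly supported in $\Omega$. It is an eigenfunction if $\Omega=X$ is compact and $u\not\equiv0$.
\end{Def}

Solutions are locally Lipschitz. We use the following notation.
\begin{itemize}
\item $Z(u)=\{u=0\}$ is the nodal set, and
\[\Sigma(u)=\Big\{x:\ \liminf_{r\to0}r^{-1}\sup_{B_r(x)}|u|=0\Big\}\]
is its degenerate part. Every zero of infinite order lies in $\Sigma(u)$.
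\item $X_r$, for $0<r\le1$, is the open set of points having an $(n,\ep_n)$-strainer of length greater than $r$ (see Section 2). Here $\ep_n$ is a small dimensional constant. The union $X_0=\bigcup_rX_r$ contains all regular points, so $X\setminus(X_0\cup\partial X)$ has Hausdorff dimension at most $n-2$ \cite{BGP,OS}.
\item $\cA(n,D,v)$ is the class of spaces $X$ with $\operatorname{diam}X\le D$ and $\cH^n(X)\ge v>0$.
\end{itemize}

Yau \cite{Y} conjectured that $\cH^{n-1}(Z(u))$ is comparable to $\sqrt\lambda$ on a closed smooth manifold. Donnelly and Fefferman \cite{DF} proved this for analytic metrics. For smooth metrics, Logunov \cite{L1,L2} proved the lower bound and a polynomial upper bound; see \cite{HS,CM} for earlier estimates. According to \cite{O}, the exponent in the upper bound must in general exceed $1/2$. On $\RCD$ spaces, \cite{CF,DPF} give lower bounds by a negative power of $\lambda$. In Section 6 we obtain the sharp order on all compact Alexandrov spaces.

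\begin{Thm}\label{lower}
There are $c_n>0$ and $\lambda_0=\lambda_0(n,D,v)$ such that every eigenfunction with $\lambda\ge\lambda_0$ on a space $X\in\cA(n,D,v)$ satisfies
\[\cH^{n-1}(Z(u))\ge c_n\,\cH^n(X)\sqrt\lambda .\]
\end{Thm}

Upper bounds are a quantitative form of unique continuation. Deng and Zhao \cite{DZ1,DZ2} proved weak unique continuation on $\RCD(K,2)$ spaces, and found harmonic functions, eigenfunctions and caloric functions with a zero of infinite order on $\RCD(K,4)$ spaces. Honda and Lu \cite{HoL} treated spaces whose regular part is a Lipschitz Riemannian manifold. In an Alexandrov space the singular points can be dense, and the metric tensor is then discontinuous on a dense set. For general equations even H\"older continuity is insufficient \cite{M}. In Section 5 we show that the classical structure of nodal sets nevertheless survives.

\begin{Thm}\label{structure}
Let $u\not\equiv0$ solve \eqref{eq} on a connected open set $\Omega\subset X$. Then $Z(u)\setminus\partial X$ is countably $(n-1)$-rectifiable, $Z(u)$ has locally finite $\cH^{n-1}$-measure in $\Omega\cap X_0$, and
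\[\dim_\cH\big(\Sigma(u)\setminus\partial X\big)\le n-2.\]
\end{Thm}

\begin{Thm}\label{upper}
There are $C,\beta$, depending only on $n,D,v$, such that every eigenfunction on $X\in\cA(n,D,v)$ satisfies
\[\cH^{n-1}(Z(u)\cap X_r)\le C\Big(\frac{1+\lambda}{r}\Big)^{\beta},\qquad0<r\le1.\]
\end{Thm}

The dimension $n-2$ is attained by $x_1x_2$ on $\R^n$. If $X=X_0$, as for a closed $C^1$ convex hypersurface, then $X=X_r$ for some $r$ and Theorem \ref{upper} bounds the whole nodal set. We do not know whether the nodal measure is finite near $X\setminus X_0$.

The theorem of \cite{DZ2} on caloric functions vanishing on an open set has the following counterpart for measurable sets.

\begin{Cor}\label{heat}
Let $X$ be compact and $u_0\in L^2(X)$. If $e^{t\Delta}u_0$ vanishes on a subset of $X\times(0,\infty)$ of positive measure, then $u_0=0$.
\end{Cor}

There is no monotone frequency function at our disposal. We start instead from Perelman's midpoint argument \cite{Pe}, and show that in a strainer chart one convex function controls the variation of the metric in each direction. We put a smoothing of this function into a Carleman weight. Letting the convexity of the weight determine the localization scale is an idea from \cite{KT}, and our norms are of the kind used in \cite{H,HT,CR}. The outcome is a maximum principle for limits of $\tau^{-1}\log|u|$. The nodal estimates then follow Logunov's scheme \cite{L1,L2}, with his combinatorial lemmas replaced by properties of these limits. This form of the argument allows the doubling index to grow as the scale decreases.

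\section{convex functions and strainer charts}

In this section we isolate the property of the metric that we need. For a positive matrix $G$ write $|e|_G^2=G(e,\bar e)$. For a convex function $f$ and a convex set $E$ put
\[\omega(f;E)=\sup_{a,b\in E}\big(f(a)+f(b)-2f(\tfrac{a+b}2)\big).\]

\begin{Def}
A measurable metric $g$ on a ball $\Omega\subset\R^n$ is \emph{$\delta$-flat} if $|g-I|\le\delta$ and there is a strictly convex $\delta$-Lipschitz function $f:\R^n\to\R$ with the following property. If $E$ is an ellipsoid centered at $0$ and $x+4E\subset\Omega$, then
\begin{equation}\label{flat}
\big||e|_{g(a)}-|e|_{g(b)}\big|\le\omega(f;x+4E)\quad\text{for all $e\in E$ and a.e. }a,b\in x+E.
\end{equation}
\end{Def}

The condition is preserved on passing to $g(x_0+r\,\cdot)$ and $r^{-1}f(x_0+r\,\cdot)$. Taking $E$ to be a ball gives
\[\operatorname{osc}_{B_r(x)}g\le Cr^{-1}\omega(f;B_{4r}(x))\le Cr^{1-n}\Delta f(B_{6r}(x)).\]
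Mollifying at scale $r$ and letting $r\to0$, we see that $g\in BV_{loc}$ and
\begin{equation}\label{BV}
|Dg|\le C\Delta f\quad\text{as measures}.
\end{equation}

An $(n,\ep)$-strainer at $x\in X$ consists of points $p_1,q_1,\dots,p_n,q_n$ whose comparison angles at $x$ exceed $\pi-\ep$ for the pairs $p_k,q_k$ and exceed $\pi/2-\ep$ for all other pairs. Its length is their least distance from $x$.

A \emph{$\delta$-chart of scale $r$ at $x$} is a $(1+\delta)$-bi-Lipschitz homeomorphism from an open neighborhood of $x$ in $(X,d/r)$ onto $B_{100}\subset\R^n$, taking $x$ to $0$, in which the metric tensor is $\delta$-flat. Here $|e|_{g(a)}=\lim_{t\downarrow0}d(a,a+te)/(rt)$ for a.e. $a$. In such a chart harmonic functions solve
\begin{equation}\label{harm}
\partial_i\big(\sqrt{\det g}\,g^{ij}\partial_ju\big)=0,
\end{equation}
see \cite{OS,KMS}.

\begin{Pro}\label{chart}
For each $\delta>0$ there is $\ep=\ep(n,\delta)>0$ such that a point with an $(n,\ep)$-strainer of length greater than $\ell\in(0,1]$ has a $\delta$-chart of every scale $r\le\ep\ell$.
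\end{Pro}

\begin{proof}
Rescale so that $r=1$. The curvature is now at least $-\ep^2$. Write $o(1)$ for quantities tending to $0$ with $\ep$. By \cite[\S\S5, 9]{BGP}, the following hold on $B_{1000}(x)$. The functions $d_{p_k}-d_{p_k}(x)$ form an open $(1+o(1))$-bi-Lipschitz map. The function $\chi=-\sum_k(d_{p_k}+d_{q_k})$ is $o(1)$-Lipschitz. All these distance functions are $o(1)$-concave along geodesics. We identify points with their coordinates.

Let $a,b\in B_{200}$, let $z$ be a geodesic midpoint of $a,b$, and let $z'=(a+b)/2$. Then
\[2(z-z')_k=2d_{p_k}(z)-d_{p_k}(a)-d_{p_k}(b)\ge-o(1)|a-b|^2,\]
and the same lower bound holds with $q_k$ in place of $p_k$. Hence
\[\chi(a)+\chi(b)-2\chi(z)\ge2|z-z'|-o(1)|a-b|^2.\]
Since $|\chi(z)-\chi(z')|\le\frac12|z-z'|$, a function $f_0=\chi+o(1)|\cdot|^2$ satisfies
\begin{equation}\label{mid}
|z-z'|+\ep|a-b|^2\le f_0(a)+f_0(b)-2f_0(z').
\end{equation}
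In particular $f_0$ is convex and $o(1)$-Lipschitz.

Let $a,b,e,E$ be as in \eqref{flat} and $\omega=\omega(f_0;x+4E)$. Put
\[d_k=2^kd(a,a+2^{-k}e),\qquad s_k=2^k\big(f_0(a+2^{-k}e)-f_0(a)\big).\]
By \eqref{mid}, $|d_k-d_{k-1}|\le4(s_{k-1}-s_k)$. Also $s_k\ge f_0(a)-f_0(a-e)$. Summing over $k$ gives
\[\big|d(a,a+e)-|e|_{g(a)}\big|\le4\omega.\]

Next consider the triangle with vertices $2a-b$, $b$, $b+2e$. By \eqref{mid}, the midpoints of its sides are within $\omega$ of $a$, $a+e$ and $b+e$. By triangle comparison, the distance between the first two midpoints is at least $\frac12d(b,b+2e)-C\ep^2(\operatorname{diam}E)^3$. The error term is at most $C\omega$, again by \eqref{mid}. Thus $d(a,a+e)\ge d(b,b+e)-C\omega$.

Exchanging $a$ and $b$ gives \eqref{flat} for $Cf_0$. Finally, extend $Cf_0$ to a convex $o(1)$-Lipschitz function on $\R^n$ and add $\ep\sqrt{1+|x|^2}$.
\end{proof}

Solutions of \eqref{harm} satisfy the Caccioppoli, Harnack and H\"older estimates. For a harmonic function in a $\delta$-chart, the gradient estimate and Bochner's inequality \cite[\S3]{ZZ2} also give
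\begin{equation}\label{bochner}
\sup_{B_2}|\na u|_g^2+\big\|\na|\na u|_g^2\big\|_{L^2(B_2)}\le C\sup_{B_3}u^2.
\end{equation}
The second term is estimated by applying Caccioppoli's inequality to $\Delta|\na u|_g^2\ge-C|\na u|_g^2$.

We smooth convex functions by the logarithmic Laplace transform (compare \cite{BE}). For a strictly convex Lipschitz function $h$ on $\R^n$ with Legendre transform $h^*$, set
\[F[h](x)=\log\int e^{p\cdot x-h^*(p)}\,dp.\]

\begin{Lem}\label{smooth}
Let $F=F[h]$ and $H=D^2F$. The following hold with constants independent of $h$.
\begin{itemize}
\item[(1)] $|\na F|\le\Lip h$, $0<H\le(\Lip h)^2I$, and
\[|D^kF(x)(e_1,\dots,e_k)|\le C_k\textstyle\prod_i|e_i|_{H(x)}\quad(k\ge2).\]
Moreover $\frac12H(x)\le H(y)\le2H(x)$ if $|y-x|_{H(x)}\le c$.
\item[(2)] $|(q-\na F(x))\cdot e|\le C|e|_{H(x)}$ for every subgradient $q\in\partial h(x)$.
\item[(3)] $|e|_{H(x)}\le C\big(1+h(x+e)+h(x-e)-2h(x)\big)$.
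\end{itemize}
\end{Lem}

\begin{proof}
The probability density proportional to $e^{p\cdot x-h^*(p)}$ is log-concave and supported in $\{|p|\le\Lip h\}$. Its mean, covariance and higher cumulants are the derivatives of $F$ at $x$. After an affine map which makes the mean $0$ and the covariance $I$, a log-concave density is at most $Ce^{-c|p|}$ everywhere and at least $c$ on $B_c$ \cite[\S5]{LV}. This gives (1); its last assertion follows by integrating the bound for $k=3$. It also gives (2), because the density is maximal at $q$.

Let $L$ be the second difference in (3). From $h^*(p)\ge p\cdot(x\pm e)-h(x\pm e)$ we get
\[p\cdot x-h^*(p)\le h(x)+L-|(p-q)\cdot e|.\]
The left side has maximum $h(x)$, so it is at least $h(x)-C$ on the ellipsoid $|p-\na F(x)|_{H(x)^{-1}}\le c$. Hence $|(p-q)\cdot e|\le L+C$ on this ellipsoid, which gives (3).
\end{proof}

\section{a maximum principle for limits of harmonic functions}

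In this section we prove the main analytic estimate. A smooth function $\theta$ is \emph{pseudoconvex} at a point if $\na\theta\ne0$ there and $D^2\theta$ has positive trace on every $2$-plane containing $\na\theta$. This condition is open in $C^2$. It is also conformally invariant, since the extra terms in the Hessian under a conformal change have zero trace on such planes.

\begin{Def}
Let $\Omega$ be a ball or $\R^n$. The class $\cP(\Omega)$ consists of the upper semicontinuous functions $\psi:\Omega\to[-\infty,\infty)$, $\psi\not\equiv-\infty$, such that $\psi+\theta$ never has a finite local maximum at a point where $\theta$ is pseudoconvex.
\end{Def}

We write $\psi_j\to\psi$ if, for every $x$, $\limsup\psi_j(x_j)\le\psi(x)$ whenever $x_j\to x$, and $\psi_j(x_j)\to\psi(x)$ for some $x_j\to x$. A sequence which is locally uniformly bounded above has a convergent subsequence. A local maximum can be made strict by a small perturbation of $\theta$. Therefore a limit of functions in $\cP(\Omega)$ lies in $\cP(\Omega)$ unless it is identically $-\infty$.

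\begin{Thm}\label{limit}
Let $u_j$ solve \eqref{harm} for $\delta_j$-flat metrics on $\Omega$, where $\delta_j\to0$. If $\tau_j\to\infty$ and $\tau_j^{-1}\log|u_j|\to\psi\not\equiv-\infty$, then $\psi\in\cP(\Omega)$.
\end{Thm}

\begin{proof}
Suppose that $\psi+\theta$ has a finite strict local maximum at $x_0$, where $\theta$ is pseudoconvex. We shall choose $R$ large, then $K$ large, and then $j$ large, and we drop the index $j$. The constants $c,C,A$, and those implicit in $\lesssim$, depend only on $n$ and $\theta$. Constants $C_R$ may also depend on $R$, but not on $K$. All points considered below tend to $x_0$ as $j\to\infty$.

\medskip\noindent\emph{Step 1: the weight and the norms.}
Put $F=F[\tau f]$, $H=D^2F$, $\eta=K^{-1/2}$ and
\begin{gather*}
\Phi=\tau\theta+K(F-F(x_0)),\qquad G_z=KH(z)+\tau I,\\
Q_\rho(z)=\{x:|x-z|_{G_z}<\rho\}.
\end{gather*}
By Lemma \ref{smooth}(1), $\Phi/\tau\to\theta$ in $C^1$, and $\mu^2:=\|G_z\|$ satisfies $\tau\le\mu^2=o(\tau^2)$. Take $K\gg R^2$. By Lemma \ref{smooth}(1) and (2), on $Q_{1000R}(z)$ the matrices $H(x)$ are within a factor $2$ of $H(z)$, and any two subgradients $q,q'$ of $f$ satisfy
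\begin{equation}\label{subgr}
|(q-q')\cdot e|\lesssim\eta|e|_{G_z}/\tau.
\end{equation}
Let $g_z$ be the mean of $g$ over $Q_1(z)$. Then \eqref{flat} gives
\[|(g-g_z)(e,e)|\lesssim\eta|e||e|_{G_z}/\tau\quad\text{a.e. on }Q_{100R}(z).\]

Make a linear change of coordinates, within $o(1)$ of an orthogonal one, so that $g_z=I$ and $G=G_z=\operatorname{diag}(\mu_i^2)$. By polarization, on $Q_{100R}(z)$,
\begin{equation}\label{gij}
|g_{ik}-\delta_{ik}|\lesssim\eta(\mu_i+\mu_k)/\tau\lesssim\ep:=\eta\mu/\tau.
\end{equation}
Let $y_i=\mu_i(x-z)_i$, and let $\xi,\Xi$ be the variables dual to $x,y$. The symbols $\na,\Delta,D^2$ always refer to $x$. The $y$-derivatives of $\Phi$ of each order $k\ge2$ are bounded by $C_k$ on $|y|\le100R$.

Let $\ell$ be the first order Taylor polynomial of $\Phi$ at $z$, and let $P=-e^\ell\Delta e^{-\ell}$. Its symbol is $\zeta\cdot\zeta$, where $\zeta=\xi+i\na\ell$. Define
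\[M=M_z=|\zeta\cdot\zeta|+|\zeta|_G+\mu^2,\qquad\|V\|_s=\|M^s(D)V\|_{L^2(dx)}.\]
The weight $M$ is comparable to $\sum_\alpha|P^{(\alpha)}|$, where $P^{(\alpha)}=\partial_\Xi^\alpha P$. By Taylor's formula,
\begin{equation}\label{temp}
M(\Xi+\Xi')\lesssim(1+|\Xi'|)^2M(\Xi),
\end{equation}
also for complex $\Xi'$. Hence, for $|s|\le1$, multiplication by a function $a(y)$ supported in $|y|\le20R$ has norm at most $CR^A\|a\|_{C^A}$ for $\|\cdot\|_s$. Fix $C_1$ so that $M\gtrsim|\zeta|^2$ when $|\xi|\ge C_1\tau$. We call these frequencies high and the others low. At all frequencies,
\begin{equation}\label{crude}
|\zeta|\lesssim(\tau/\mu)M^{1/2}.
\end{equation}

We claim that $M_{z'}\lesssim R^2M_z$ for $z'\in Q_{50R}(z)$. Passing from $z$ to $z'$ changes $G$ by a bounded factor. It replaces $\zeta$ by a vector $\zeta'$, through a shift of $\Xi$ of size $O(R)$, which is covered by \eqref{temp}. It also replaces $\zeta'\cdot\zeta'$ and $|\zeta'|_G$ by $g_{z'}^{-1}(\zeta',\zeta')$ and $|g_{z'}^{-1}\zeta'|_G$. The entries of $g_{z'}^{-1}-I$ are $O(\eta(\mu_i+\mu_k)/\tau+\ep^2)$. So this last change is $O(|\zeta'|_G+\mu^2)$ at low frequencies and $O(|\xi|^2)$ at high ones, which proves the claim.

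Fix a radial $\chi\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, write $\chi_\rho=\chi(y/\rho)$, and set
\[W(z)=\|\chi_1e^\Phi u\|_{1/2},\qquad W^*(z)=\sup_{Q_{20R}(z)}W.\]
Here $W$ is computed at each point with the norm and cutoff of that point. Use a partition of unity by $y$-balls of radius $\frac12$, and the claim with $z,z'$ exchanged. This gives
\begin{equation}\label{cover}
\|ae^\Phi u\|_{1/2}\le CR^A\|a\|_{C^A}W^*(z)\quad\text{if }\operatorname{supp}a\subset\{|y|\le10R\}.
\end{equation}
Our aim is to show that $W(z)\le\frac12W^*(z)$.

\medskip\noindent\emph{Step 2: an $L^2$ estimate.}
Let $\Phi'=\Phi-c_0|y|^2$ and $P'=-e^{\Phi'}\Delta e^{-\Phi'}$. We claim that, for a small $c_0=c_0(\theta)>0$,
\begin{equation}\label{L2}
\|V\|_1\le CR^A\|P'V\|_0,\qquad V\in C_c^\infty(\{|y|<6R\}).
\end{equation}
Put $p=\na\Phi'=\tau(\na\theta(x_0)+o(1))$. Then $P'=S+T$, where $S=-\Delta-|p|^2$ and $T=2p\cdot\na+\Delta\Phi'$. Integration by parts gives
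\begin{equation}\label{comm}
2\operatorname{Re}\langle SV,TV\rangle=\int4D^2\Phi'(\na V,\na\bar V)+\big(4D^2\Phi'(p,p)-\Delta^2\Phi'\big)|V|^2.
\end{equation}
For $c_0\le1/6$ we have $D^2\Phi'\ge\tau\Theta+c_0G$, where $\Theta=D^2\theta-4c_0I$. By pseudoconvexity, if $c_0$ is small there is $\kappa=\kappa(\theta)\in\R$ such that
\[\Theta(p,p)\ge\kappa|p|^2,\qquad\Theta(e,e)\ge-\kappa|e|^2-C\tau^{-2}(p\cdot e)^2\quad(e\in\R^n).\]
Also $|\Delta\Phi'|\lesssim\mu^2$ and $|\Delta^2\Phi'|\lesssim\eta^2\mu^4+\tau$. Thus
\begin{align*}
\|P'V\|_0^2\ge{}&\|SV\|_0^2+\|TV\|_0^2+4c_0\int\big(|\na V|_G^2+|p|_G^2|V|^2\big)\\
&-4\kappa\tau\langle SV,V\rangle-C\tau^{-1}\|TV\|_0^2-C\big((\eta^2+\tau^{-1})\mu^4+\tau\big)\|V\|_0^2.
\end{align*}
We have $|p|_G^2\gtrsim\tau^3$. Poincar\'e's inequality in the direction with the largest $\mu_i$ gives $\mu^4\|V\|_0^2\lesssim R^2\int|\na V|_G^2$. So the second line is absorbed for large $K$ and $j$.

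Since $|p-\na\ell|_G\lesssim R\mu^2$, it follows that $\|P^{(\alpha)}V\|_0\lesssim R^2\|P'V\|_0$ for $\alpha\ne0$. By Leibniz' formula,
\begin{equation}\label{leib}
P'=P+\sum_{\alpha\ne0}a_\alpha(y)P^{(\alpha)},
\end{equation}
where the $a_\alpha$ and their derivatives are $O(R^2)$ on $|y|\le20R$. This proves \eqref{L2}.

\medskip\noindent\emph{Step 3: shifting the norms.}
We claim that
\begin{equation}\label{half}
\|V\|_{1/2}\le CR^A\|P'V\|_{-1/2}
\end{equation}
for $V\in H^1$ supported in $|y|\le2R$. By density we may take $V\in C_c^\infty(\{|y|<3R\})$. As in \cite[\S10.1]{H}, for $B\ge1$ put
\[M_B(\Xi)=\sup_{\Xi'\in\R^n}M(\Xi+\Xi')(1+|\Xi'|/B)^{-2},\qquad b=M_B^{-1/2}.\]
Then $M\le M_B\lesssim B^2M$ and $|b(\Xi+\Xi')-b(\Xi)|\le B^{-1}|\Xi'|b(\Xi)$. Let $U=b(D)V$. Taking Fourier transforms, we get
\[\|[b(D),a]V'\|_s\le CR^AB^{-1}\|a\|_{C^A}\|b(D)V'\|_s,\qquad s=0,1,\]
for any $V'$ and any $a(y)$ supported in $|y|\le20R$. In particular
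\[\|U-\chi_{3R}U\|_1\le CR^AB^{-1}\|U\|_1.\]
By \eqref{leib}, the operator $\chi_{6R}P'$ has norm at most $CR^A$ from $\|\cdot\|_1$ to $\|\cdot\|_0$, and
\[\|\chi_{6R}P'U-b(D)P'V\|_0\le CR^AB^{-1}\|U\|_1.\]
Applying \eqref{L2} to $\chi_{3R}U$, we find $\|U\|_1\le CR^A(\|P'V\|_{-1/2}+B^{-1}\|U\|_1)$. Choose $B=2CR^A$ and use $\|V\|_{1/2}\lesssim B\|U\|_1$. This gives \eqref{half}.

\medskip\noindent\emph{Step 4: a trace inequality.}
Let $h$ be $\tau f/\eta$ minus a supporting affine function at $z$. We claim that
\begin{equation}\label{trace}
\int|V|^2\,d\Delta h\lesssim\mu^{2/3}\|V\|_1^{2/3}\|V\|_0^{4/3},\qquad V\in C_c^\infty(\{|y|<20R\}).
\end{equation}
Put $\sigma=(\mu^2\|V\|_0/\|V\|_1)^{2/3}\le1$ and $h_\sigma=\sigma F[h/\sigma]$. By \eqref{subgr} and Lemma \ref{smooth}(3), $D^2F[h/\sigma]\lesssim\sigma^{-2}G$ on $|y|<20R$. The other parts of that lemma now give
\begin{gather*}
|\na(h-h_\sigma)\cdot e|^2\lesssim\sigma D^2h_\sigma(e,e)\lesssim|e|_G^2,\qquad|\na h_\sigma\cdot e|\lesssim|e|_G,\\
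\Delta h_\sigma\lesssim\sigma^{-1}\mu^2,\qquad|\Delta^2h_\sigma|\lesssim\sigma^{-3}\mu^4.
\end{gather*}
The operator $S_0=-\Delta-|\na\ell|^2$ has symbol $\operatorname{Re}\zeta\cdot\zeta$. As in \eqref{comm},
\begin{align*}
4\int D^2h_\sigma(\na V,\na\bar V)&=2\operatorname{Re}\langle S_0V,2\na h_\sigma\cdot\na V+V\Delta h_\sigma\rangle+\int|V|^2\Delta^2h_\sigma\\
&\lesssim\|V\|_1^2,
\end{align*}
by the choice of $\sigma$. Hence
\begin{align*}
\int|V|^2\,d\Delta h&=\int|V|^2\Delta h_\sigma-2\operatorname{Re}\int\bar V\,\na(h-h_\sigma)\cdot\na V\\
&\lesssim\sigma^{-1}\mu^2\|V\|_0^2+\sigma^{1/2}\|V\|_0\|V\|_1,
\end{align*}
which is \eqref{trace}.

\medskip\noindent\emph{Step 5: the rough part of the operator.}
Write $\partial_i^\pm=\partial_i\pm\partial_i\ell$ and
\[E(v,w)=\int\chi_{4R}\big(\sqrt{\det g}\,g^{ik}-\delta_{ik}\big)\,\partial_i^-v\,\partial_k^+\bar w.\]
We claim that
\begin{equation}\label{rough}
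|E(v,w)|\le C_R\,\eta\,\|v\|_{1/2}\|w\|_{1/2},\qquad v,w\in H^1(\R^n).
\end{equation}
The coefficients of $E$ are $c_{ik}+O(\ep^2)$, where
\[c_{ik}=\chi_{4R}\big(\tfrac12\operatorname{tr}(g-I)\delta_{ik}-(g_{ik}-\delta_{ik})\big)=O(\ep).\]
Since $\ep\tau/\mu=\eta$, \eqref{crude} gives the required bound for the $O(\ep^2)$ part. It also does so for the $c_{ik}$ part when $v$ or $w$ has only high frequencies.

So assume that both have only low frequencies. Let $M_a=2^a\mu^2$ for integers $a\ge0$, and let $v_a,w_a$ be the Fourier projections to $\{M_a\le M<M_{a+1}\}$. These are smooth functions. On them each $\partial_i^\pm$ has norm $O(\tau)$ and preserves the Fourier support.

By \eqref{BV}, $|Dc|\lesssim(\eta/\tau)(\Delta h+\mu^2dx)$. Thus \eqref{trace}, applied to $\chi_{8R}v_a$, gives
\[\int|v_a|^2\,d|Dc|\le C_R(\eta/\tau)\,2^{-a/3}M_a\|v_a\|_0^2.\]
The same holds for $w_a$, $\partial_i^-v_a$ and $\partial_i^+w_a$.

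Consider $I_{ab}=\int c_{ik}\,\partial_i^-v_a\,\partial_k^+\bar w_b$. If $a\le b$, integrate by parts:
\[I_{ab}=-\int c_{ik}(\partial_k^-\partial_i^-v_a)\bar w_b-\int(\partial_i^-v_a)\bar w_b\,d(\partial_kc_{ik}).\]
In the first integral, the trace part of $c_{ik}$ multiplies $Pv_a$. For the other part we use \eqref{gij} and $(\mu_i+\mu_k)|\zeta_i\zeta_k|\lesssim\tau M$. So this integral is $O(\eta M_a\|v_a\|_0\|w_b\|_0)$. The second is estimated by the Cauchy--Schwarz inequality for $|Dc|$. If $a>b$ we move the derivative onto $w_b$ instead. In both cases
\[|I_{ab}|\le C_R\,\eta\,\big(2^{-|a-b|/2}+2^{-(a+b)/6}\big)\|v_a\|_{1/2}\|w_b\|_{1/2},\]
and Schur's test proves \eqref{rough}.

\medskip\noindent\emph{Step 6: conclusion.}
Let $v=e^\ell u$ and $V=\chi_Re^{\Phi'}u$, so that
\[P'V=\chi_Re^{\Phi'-\ell}Pv+e^{\Phi'-\ell}[P,\chi_R]v.\]
By \eqref{harm}, $\langle Pv,w\rangle=-E(\chi_{2R}v,w)$ for $w$ supported in $|y|\le2R$. By \eqref{rough} and \eqref{cover}, the first term therefore has $\|\cdot\|_{-1/2}$-norm at most $C_R\eta W^*(z)$.

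The second term has the form $\sum_{\alpha\ne0}b_\alpha(y)P^{(\alpha)}(\chi_{2R}e^\Phi u)$. Each $b_\alpha$ is $e^{-c_0|y|^2}$ times a function supported in $R\le|y|\le2R$ whose derivatives are $O(R^A)$. Hence \eqref{half} and \eqref{cover} give
\[W(z)\lesssim\|V\|_{1/2}\le\big(CR^Ae^{-c_0R^2}+C_R\eta\big)W^*(z).\]
Choosing $R$ and then $K$ large, we obtain $W(z)\le\frac12W^*(z)$.

On the other hand, local boundedness and Caccioppoli's inequality give
\[e^{\Phi(z)-o(\tau)}|u(z)|\le W(z)\le e^{\Phi(z)+o(\tau)}\sup_{B_{4/\sqrt\tau}(z)}|u|\]
on a fixed small closed ball $\bar B$ about $x_0$. Choose $z_j\in\bar B$ with $W(z_j)\ge\frac23\sup_{\bar B}W>0$. Since the maximum of $\psi+\theta$ at $x_0$ is strict, $z_j\to x_0$. Then $Q_{20R}(z_j)\subset\bar B$ for large $j$, and we have a contradiction.
\end{proof}

\section{frequency estimates}

We now study the class $\cP$ and derive a substitute for frequency monotonicity. For an upper semicontinuous function $\psi$ put
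\begin{gather*}
m(x,r)=\max_{\bar B_r(x)}\psi,\qquad N(x,r)=m(x,2r)-m(x,r),\\
N^*(x,r)=\sup_{|y-x|\le2r}N(y,r).
\end{gather*}
For a solution $u$ we take $\psi=\log|u|$, so that $N$ is the doubling index. If consecutive points of $x_0,\dots,x_J$ are at distance at most $r$, then
\begin{equation}\label{walk}
m(x_J,r)-m(x_0,r)\le\sum_{k<J}N(x_k,r).
\end{equation}

\begin{Lem}\label{convex}
For $\psi\in\cP(\Omega)$, the function $m(x,r)$ is finite, continuous, and convex in $\log r$. If $\psi_j\to\psi$, then $m_j\to m$ locally uniformly.
\end{Lem}

\begin{proof}
Take $x=0$. If convexity fails, there are $r_1<r<r_2$ and an affine function $l$ with $l(\log r_i)>m(0,r_i)$ and $l(\log r)<m(0,r)$. Since $m$ is nondecreasing, $l$ is increasing. For small $\ep>0$, the function $\theta=-l(\log|y|)+\ep(\log|y|)^2$ is pseudoconvex on $r_1\le|y|\le r_2$, and $\psi+\theta$ has an interior maximum there. This is impossible.

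The same argument shows that $m(x,r)=-\infty$ for one $r$ implies it for all $r$. By connectedness this would force $\psi\equiv-\infty$. Hence $m$ is finite and continuous in $r$. The remaining assertions follow by comparing nested balls.
\end{proof}

For $\psi\in\cP$, both $N(x,r)$ and $N^*(x,r)$ therefore decrease, as $r\downarrow0$, to the same upper semicontinuous function $\nu(x)$. It vanishes wherever $\psi$ is finite.

\begin{Pro}\label{mono}
For each $\gamma>0$ there are $\delta,N_0>0$ with the following property. If $u\not\equiv0$ solves \eqref{harm} for a $\delta$-flat metric on $\Omega$ and $\bar B_{2r}(x)\subset\Omega$, then $N(x,r)<\infty$ and
\[N(x,r/2)\le(1+\gamma)\max\{N(x,r),N_0\}.\]
\end{Pro}

\begin{proof}
First assume that $m(x,r)>-\infty$, and normalize $x=0$, $r=1$, $m(0,1)=0$. Suppose the inequality fails with $\delta=1/j$ and $N_0=j$, and let $\tau_j$ be its right side. Theorem \ref{limit} yields $\psi\in\cP(B_2)$ with $m(0,\frac12)\le-1$, $m(0,1)=0$ and $\psi\le(1+\gamma)^{-1}$. This contradicts Lemma \ref{convex}.

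In particular, if $u$ vanishes on $B_{r/2}(x)$ then it vanishes on $B_r(x)$. So $m$ is always finite.
\end{proof}

The next result takes the place of the simplex and hyperplane lemmas of \cite{L1}.

\begin{Pro}\label{lelong}
For $\psi\in\cP(\Omega)$, the set $\{\nu>0\}$ has Hausdorff dimension at most $n-2$.
\end{Pro}

\begin{proof}
We begin with Federer's blow-up argument. Suppose that $\cH^d(L\cap\{\nu>0\})>0$ for some $d>n-2$ and some compact $L\subset\Omega$. Let $L_s=L\cap\{\nu\ge s\}$ and $t=\sup\{s:\cH^d(L_s)>0\}\in(0,\infty)$. Take $s_j\uparrow t$. By the density theorem for Hausdorff content, there are $x_j\in L_{s_j}$ with $\nu(x_j)\le t$, and arbitrarily small $r_j$, such that
\[\cH^d_\infty(L_{s_j}\cap\bar B_{r_j}(x_j))\ge cr_j^d.\]
We also require $N(x_j,jr_j)\le t+1/j$. Rescale about $x_j$, subtract $m(x_j,r_j)$, pass to a limit, and multiply by $(\log2)/t$. We get a new function $\psi\in\cP(\R^n)$ with $m(0,r)=\log r$, and a compact set $S$ with $\cH^d_\infty(S)>0$ on which $\nu\ge\log2$.

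For $y\in S$, the function $m(y,r)-\log r$ is nondecreasing and tends to $0$ as $r\to\infty$. Hence
\begin{equation}\label{spine}
\psi(x)\le\log|x-y|\quad\text{for }y\in S.
\end{equation}
Since $d>n-2$, the set $S$ contains linearly independent vectors $y_1,\dots,y_{n-1}$. Let $\pm e_n$ be the unit vectors normal to them, and let $e=\sum y_i$.

Write $x=\exp(s)\omega$ with $\omega\in S^{n-1}$. The function $\psi-s$ is nonpositive, and its zero set $\Gamma\subset\R\times S^{n-1}$ is closed and meets every slice $\{s\}\times S^{n-1}$. Let $\Gamma_\infty\ne\emptyset$ be the compact set of limit directions of $\Gamma$ as $s\to\infty$. By \eqref{spine}, $\omega\cdot y_i\le0$ on $\Gamma_\infty$ for all $i$. Therefore $\omega\cdot e\le-c\dist(\omega,\R e_n)$ on $\Gamma_\infty$.

We choose $\omega_0\in\Gamma_\infty$ and a smooth function $w$ on $S^{n-1}$ such that $\operatorname{Hess}w(\omega_0)>0$ and $w|_{\Gamma_\infty}$ has a strict local maximum at $\omega_0$. Recall that the spherical Hessian of $\omega\cdot e$ is $-(\omega\cdot e)$ times the metric.
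\begin{itemize}
\item If $\Gamma_\infty$ contains $e_n$ or $-e_n$, call this point $\omega_0$ and let $w=\omega\cdot e+|\omega-\omega_0|^2$.
\item Otherwise let $\omega_0$ maximize $\omega\cdot e$ on $\Gamma_\infty$, and let $w$ be $\omega\cdot e$ minus a small multiple of $|\omega-\omega_0|^2$.
\end{itemize}
Fix a small closed ball $U$ about $\omega_0$, and $\sigma>0$ with $\operatorname{Hess}w\ge3\sigma$ on $U$.

Take $(s_1,\omega_1)\in\Gamma$ with $s_1$ large and $\omega_1$ close to $\omega_0$. Let $Q=[s_1-1,s_1+1]\times U$. The function $\phi=w(\omega)-\sigma(s-s_1)^2$ is larger at $(s_1,\omega_1)$ than anywhere on $\Gamma\cap\partial Q$. By upper semicontinuity, $\psi-s+\ep\phi$ has an interior maximum in $Q$ for small $\ep>0$.

In the cylindrical metric, the trace of the Hessian of $\theta=-s+\ep\phi$ on a plane containing $\na\theta$ is at least $\ep(\sigma-O(\ep))$. So $\theta$ is pseudoconvex, a contradiction.
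\end{proof}

\begin{Lem}\label{thick}
If $\psi\in\cP(\Omega)$ and $\psi(x)>t$, then $\{\psi>t\}$ has positive measure in every neighborhood of $x$.
\end{Lem}

\begin{proof}
We claim that there is a dyadic $r_0=r_0(n)\le\frac14$ such that
\begin{equation}\label{avg}
\fint_{B_1}N^*(y,r_0)\,dy\le\tfrac12N^*(0,1)\quad\text{for all }\psi\in\cP(B_5).
\end{equation}
Otherwise take counterexamples with $r_0\to0$, $m(0,1)=0$ and $N^*(0,1)=1$. By \eqref{walk} they are at most $3$ on $B_4$. By monotonicity in the radius, a limit satisfies $\fint_{B_1}N^*(y,s)\,dy\ge\frac12$ for every small $s$. This is impossible because $\nu=0$ a.e.

Rescale \eqref{avg} to balls of radius $r_0^k$ and integrate over their centers. By induction,
\[\int_{B_{1/2}}N^*(y,r_0^k)\,dy\le C2^{-k}N^*(0,1).\]
Since $m(y,1)-\psi(y)=\sum_{i\ge1}N(y,2^{-i})$ and $m(y,1)\ge\psi(0)$, we get $\int_{B_{1/2}}(\psi(0)-\psi)_+\le CN^*(0,1)$. Now apply this to small balls about $x$ and use $\nu(x)=0$.
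\end{proof}

\section{upper bounds for nodal sets}

In this section we prove Theorems \ref{structure} and \ref{upper} and Corollary \ref{heat}. We begin with a local estimate.

\begin{Pro}\label{localup}
For $n-2<d\le n-1$ there are $\delta,\alpha,C>0$ such that every harmonic function $u\not\equiv0$ in a $\delta$-chart satisfies
\[\cH^d(\Sigma(u)\cap\bar B_1)=0,\qquad\cH^{n-1}(Z(u)\cap\bar B_1)\le C(1+N^*(0,1))^\alpha.\]
\end{Pro}

\begin{proof}
Fix $d'\in(n-2,d)$. All covering balls $B_{r_i}(y_i)$ below have centers in $\bar B_1$ and dyadic radii at most $\frac12$.

\medskip\noindent\emph{Large index.}
We claim that there is $r_0>0$ such that, if $\delta\le r_0$ and $N^*(0,1)\ge1/r_0$, then $\bar B_1$ is covered by at most $1/r_0$ balls with $r_i\ge r_0$ and
\begin{equation}\label{bad}
\sum\big\{r_i^d:\ N^*(y_i,r_i)>\tfrac12N^*(0,1)\big\}\le\tfrac18.
\end{equation}
Otherwise take counterexamples with $r_0\to0$, normalize $m_j(0,1)=0$, and put $\tau_j=N_j^*(0,1)$. Theorem \ref{limit} gives a limit $\psi\in\cP(B_4)$. By Proposition \ref{lelong}, finitely many balls with $\sum r_i^d\le\frac18$ cover the compact set $\{\nu\ge\frac14\}\cap\bar B_1$. Finitely many further balls with $N^*<\frac13$ cover the rest. By Lemma \ref{convex} this cover works for large $j$, a contradiction.

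Choose $\alpha$ with $2^{-\alpha}\le r_0/4$. Then choose $\gamma>0$ with
\[(1+\gamma)^{\alpha\log_2(1/r_0)}\le2,\qquad(1+\gamma)^\alpha\le2^{d-d'}.\]
Take $\delta\le r_0$ and $N_0\ge1/r_0$ as in Proposition \ref{mono}, and put $\bar N=\max\{N^*,N_0\}$. That proposition gives
\begin{equation}\label{drift}
\bar N(y,2^{-k})\le(1+\gamma)^k\bar N(0,1),\qquad y\in\bar B_1,\ k\ge1.
\end{equation}
If $N^*(0,1)\ge2N_0$, then by \eqref{bad} and \eqref{drift} the cover satisfies
\begin{equation}\label{contract}
\sum_ir_i^d\,\bar N(y_i,r_i)^\alpha\le\tfrac12\bar N(0,1)^\alpha.
\end{equation}

\medskip\noindent\emph{Bounded index.}
Let $N^*(0,1)\le2N_0$ and $\sup_{B_1}|u|=1$. Put $w=|\na u|_g^2$ and
\[Y=\Big\{x\in Z(u)\cap\bar B_1:\ \fint_{B_\rho(x)}w\ge c_*\text{ for all }\rho\le c_*\Big\}.\]
We claim that the $\cH^{d'}_\infty$-content of $(Z(u)\cap\bar B_1)\setminus Y$ is as small as we like if $c_*$ and $\delta$ are small.

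We argue by compactness, as in \cite{HL}. Along a sequence with $\delta\to0$, a subsequence of the functions converges locally uniformly in $B_4$ to a Euclidean harmonic function $u_\infty\not\equiv0$. The set $\{u_\infty=0,\ \na u_\infty=0\}$ has dimension at most $n-2$, so it has a neighborhood $O$ of small content. On $(Z(u)\cap\bar B_1)\setminus O$, $|\na u_\infty|$ is eventually bounded below. By Poincar\'e's inequality, for each small $\rho_0$ we eventually have $\fint_{B_{\rho_0}(x)}w\ge c_1$ at these points, with $c_1>0$ independent of $\rho_0$.

Let $2\sigma=d'-n+2$. Suppose that $\int_{B_\rho(x)}|\na w|^2\le\rho^{n-2+\sigma}$ for all $\rho\le\rho_0$. Summing Poincar\'e's inequality over dyadic scales gives
\[\fint_{B_\rho(x)}w\ge c_1-C\rho_0^{\sigma/2}\ge c_1/2\quad(\rho\le\rho_0).\]
By \eqref{bochner} and Vitali's lemma, the remaining points have $\cH^{d'}_\infty$-content at most $C\rho_0^\sigma$. This proves the claim.

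We can thus fix $c_*,\delta$ so that $(Z(u)\cap\bar B_1)\setminus Y$ is covered by balls with $\sum r_i^{d'}\le\frac12$. By \eqref{drift}, these again satisfy \eqref{contract}.

Caccioppoli's inequality shows that $Y\cap\Sigma(u)=\emptyset$. Testing the equation with a cutoff times the truncation of $u$ at height $t$ gives $\int_{B_2\cap\{|u|<t\}}w\le Ct$. By \eqref{bochner}, a ball of radius $\rho\le c_*$ centered on $Y$ lies in $\{|u|<C\rho\}$. So there are at most $C\rho^{1-n}$ disjoint balls of this kind, and $\cH^{n-1}(Y)\le C$.

\medskip\noindent\emph{Iteration.}
Repeat the construction in each covering ball, after rescaling. By \eqref{contract}, the balls of generation $k$ satisfy
\[\sum r^{n-1}\le\sum r^d\le2^{-k}\bar N(0,1)^\alpha.\]
The points covered in every generation form an $\cH^d$-null set. All other zeros lie in rescaled sets $Y$. These miss $\Sigma(u)$ and have total measure at most $C\bar N(0,1)^\alpha$.
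\end{proof}

To treat \eqref{eq} we use the harmonic function $U(x,t)=u(x)e^{\sqrt\lambda t}$ on $X\times\R$. We have $Z(U)=Z(u)\times\R$ and $\Sigma(U)=\Sigma(u)\times\R$. For Borel sets $E$ in a chart, $\cH^{d+1}(E\times[0,r])$ is comparable to $r\cH^d(E)$ \cite[\S2.10]{F}. A shortened strainer at $x$ extends to a strainer at $(x,0)$.

Fix $\delta$ so small that, in dimension $n+1$, Proposition \ref{mono} holds with $\gamma=1$, Proposition \ref{localup} holds with $d=n$, and Theorem \ref{nad} below holds. By Proposition \ref{chart} we can then \emph{fix $\ep_n$} so that, for $x\in X_r$, both $x\in X$ and $(x,0)\in X\times\R$ have $\delta$-charts of all scales up to $c(n)r$.

We also use that regular points are dense, and that a shortest path between regular points consists of regular points \cite{P1}.

\begin{proof}[Proof of Theorem \ref{structure}]
Any two regular points of $\Omega$ are joined in $\Omega$ by a broken geodesic of regular points. By Proposition \ref{mono}, $U$ therefore does not vanish identically in any chart. Proposition \ref{localup} now gives local finiteness in $\Omega\cap X_0$.

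A regular point has a $\delta'$-chart for every $\delta'>0$, and the interior singular points have dimension at most $n-2$. So the same proposition gives the bound for $\Sigma(u)$.

In a chart in $\Omega\cap X_0$, the boundary of $\{u>0\}$ has locally finite $\cH^{n-1}$-measure. Hence this set has locally finite perimeter. At a point of $Z(u)\setminus\Sigma(u)$, Harnack's inequality for $U$ and the Lipschitz bound show that $\{u>0\}$ and $\{u<0\}$ both have positive lower density. Such points lie in the essential boundary of $\{u>0\}$, which is rectifiable \cite[\S4.5]{F}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Normalize $\max|u|=|u(x_0)|=1$. For a ball $B\subset X$ put
\[a(B)=1+\sqrt\lambda-\log\sup_B|u|.\]
Call $B_s(x)$ \emph{good} if $s\le10^{-3}$ and $(x,0)$ has a $\delta$-chart of scale $s$. In this chart $\log|U|\le\sqrt\lambda$, so $N(y,16)\le a(B_s(x))$ for $|y|\le11$. Proposition \ref{mono} then gives
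\begin{equation}\label{step}
N^*(0,1)+a(B_{s/10}(x'))\le Ca(B_s(x))\quad\text{if }d(x,x')\le10s.
\end{equation}
The ball $B_{s/10}(x')$ is again good.

There are $c_1,J>0$, depending on $n,D,v$, with the following properties for $s\le D$.
\begin{itemize}
\item[(1)] Every ball of radius $s$ contains a good ball of radius $c_1s$.
\item[(2)] Let $B,B'$ have radii in $[c_1s/2,c_1s]$ and centers within $2s$. Then there is a chain of at most $J$ good balls of a common radius $\rho\ge s/J$, with consecutive centers within $\rho$, which starts inside $B$ and ends inside $B'$.
\end{itemize}
Both follow by contradiction. The pointed spaces $(X,d/s)$ subconverge to an $n$-dimensional Alexandrov space. In the limit, choose a regular point in each ball, and join them by a shortest path. The points of this path have strainers of a uniform length, and these lift to the approximating spaces.

By (2) and \eqref{step}, $a(B')\le Ca(B)$ for good balls as in (2). The gradient estimate gives $|u|\ge\frac12$ within distance $c(1+\lambda)^{-1/2}$ of $x_0$. Let $x\in X_r$. Use (1) at dyadic scales about $x_0$, from $c(1+\lambda)^{-1/2}$ up to $D$, and then about $x$, from $D$ down to $cr$. This takes $O(1+\log((1+\lambda)/r))$ steps, so
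\[a(B_{cr}(x))\le C\big((1+\lambda)/r\big)^{C}.\]
Cover $X_r$ by $Cr^{-n}$ balls $B_{cr/2}(x)$ with $x\in X_r$. In each of them apply \eqref{step} and Proposition \ref{localup}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{heat}]
We follow the reduction in \cite{DZ2}. Write $e^{t\Delta}u_0=\sum_ke^{-\lambda_kt}u_k$, where the eigenvalues $\lambda_k$ are distinct. For each $x$ this Dirichlet series converges absolutely and is analytic for $t>0$. By Fubini's theorem it vanishes identically for $x$ in a set of positive measure. Every $u_k$ vanishes on that set, so $u_k\equiv0$ by Theorem \ref{structure}.
\end{proof}

\section{lower bounds for nodal sets}

Theorem \ref{lower} will follow from a local statement. Its Euclidean case was conjectured by Nadirashvili and proved in \cite{L2}.

\begin{Thm}\label{nad}
There are $\delta,c>0$, depending only on $n$, such that every solution of \eqref{harm} for a $\delta$-flat metric on $B_{100}$ with $u(0)=0$ satisfies $\cH^{n-1}(Z(u)\cap B_1)\ge c$.
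\end{Thm}

As in \cite{L2,LPS}, we look for balls on which the growth is stable. Let $\Lambda=80\cdot2^n$. Call $(x,r)$ \emph{stable} if $N(x,r)>0$ and
\[m(x,20r)-m(x,r)\le\Lambda N(x,r).\]
Suppose that this inequality fails with $\Lambda/2$ in place of $\Lambda$, and let $s\in[r/2,r]$. Apply \eqref{walk} with $40$ steps from $x$ to a maximum point in $\bar B_{20r}(x)$. This gives
\begin{equation}\label{select}
N(y,s)\ge2^nN(x,r)\quad\text{for some }y\in\bar B_{20r}(x).
\end{equation}

\begin{Lem}\label{branch}
There is $c_2=c_2(n)>0$ with the following property. Let $u$ solve \eqref{harm} near $\bar B_{20}$ for a $c_2$-flat metric. Suppose that $(0,1)$ is stable and $N(0,1)\ge1/c_2$. Then there are stable pairs $(y_i,r_i)$ such that the balls $\bar B_{20r_i}(y_i)\subset B_{20}$ are disjoint and
\[c_2\le r_i\le\tfrac12,\qquad N(y_i,r_i)\ge c_2N(0,1),\qquad\sum_ir_i^{n-1}\ge2.\]
\end{Lem}

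\begin{proof}
A sequence of counterexamples with $c_2\to0$ gives, by Theorem \ref{limit}, a function $\psi\in\cP(B_{20})$ with $m(0,1)=0$ and $m(0,2)=1$. By Lemma \ref{convex} it suffices to find such a finite family for $\psi$, stable with constant $\Lambda/2$.

By Lemma \ref{thick}, $\{\psi>\frac12\}\cap B_3$ has positive measure. So there are a vector $e$ and a compact set $E\subset B_{1/2}$ of positive measure with $E+e\subset\{\psi>\frac12\}\cap B_3$. By Proposition \ref{lelong}, almost every line parallel to $e$ misses $\{\nu>0\}$. After shrinking $E$ we may therefore assume that $\nu=0$ on the compact set $\Gamma=E+[0,1]e$.

Let $\eta>0$. By Dini's theorem, for small $r$ we have $N(y,s)\le\eta$ whenever $s\le r$ and $\dist(y,\Gamma)\le40r$. For $y\in E$, apply \eqref{walk} along $[y,y+e]$ with $O(1/r)$ equal steps, and integrate over $E$. This gives $\int_\Gamma N(y,r)\,dy\ge cr$, with $c>0$ independent of $\eta$ and $r$. Averaging over translates of the lattice $200r\mathbb Z^n$, we find $200r$-separated points $x_i\in\Gamma$ with $N(x_i,r)>0$ and
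\[r^{n-1}\sum_iN(x_i,r)\ge c.\]

Starting from $(x_i,r)$, apply \eqref{select} repeatedly, halving the radius each time, until the pair is stable with constant $\Lambda/2$. The centers stay within $40r$ of $x_i$. Hence the process stops after $k_i$ steps, where $2^{nk_i}N(x_i,r)\le\eta$. The final balls $\bar B_{20r_i}(y_i)$ are disjoint, and
\[\sum_ir_i^{n-1}=r^{n-1}\sum_i2^{-(n-1)k_i}\ge c/\eta.\]
It remains to take $\eta\le c/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nad}]
We may assume that $u\not\equiv0$. We use two standard facts.

First, by Harnack's inequality there is $N_1=N_1(n)\ge1$ such that $u$ has a zero in $B_{3r}(x)$ whenever $N(x,r)\ge N_1$.

Second, suppose that $u(z)=0$ and $N(z,r)\le L$. By the Harnack and H\"older estimates, $B_{2r}(z)$ contains two balls of radius $c_Lr$ on which $u$ has opposite signs. Each segment between corresponding points of these balls meets $Z(u)$. Push the normalized measure of a cross-section forward to the first zero on each segment. We obtain a probability measure $\pi$ on $Z(u)\cap B_{2r}(z)$ such that
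\begin{equation}\label{frost}
\pi(B_s(y))\le C_L(s/r)^{n-1}\quad\text{for all }y,s.
\end{equation}

We now show that if $(x,r)$ is stable and $N(x,r)\ge N_1$, then
\begin{equation}\label{stable}
\cH^{n-1}(Z(u)\cap\bar B_{20r}(x))\ge cr^{n-1}.
\end{equation}
Rescale so that $r=1$. Form a tree of stable pairs by applying Lemma \ref{branch} to each pair with $N\ge N_1/c_2$. All pairs in the tree have $N\ge N_1$, so every infinite branch converges to a zero of $u$. A terminal pair $(y,\rho)$ has a zero $z\in B_{3\rho}(y)$, and $N(z,4\rho)\le\Lambda N_1/c_2$ by stability. So $B_{20\rho}(y)$ carries a measure as in \eqref{frost}.

Give the root mass $1$, and divide the mass of each pair among its children in proportion to $r_i^{n-1}$. A pair $(y,\rho)$ receives mass at most $\rho^{n-1}$. At terminal pairs, distribute the mass according to \eqref{frost}. This defines a probability measure $\pi$ on $Z(u)\cap\bar B_{20}(x)$.

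Let $B$ be a ball of radius $s<1$. Stop each branch at the first pair with $\rho\le s$, or at its terminal pair if that comes earlier. The resulting balls $\bar B_{20\rho}(y)$ are disjoint and have $\rho\ge c_2s$. Hence at most $C$ of them meet $B$, and each contributes at most $Cs^{n-1}$ to $\pi(B)$. The mass distribution principle gives \eqref{stable}.

We can also apply Lemma \ref{branch} for $k$ full generations before using \eqref{stable}, provided that $c_2^kN(x,r)\ge N_1$. Each generation at least doubles $\sum r_i^{n-1}$. So \eqref{stable} improves to
\begin{equation}\label{gain}
\cH^{n-1}(Z(u)\cap\bar B_{20r}(x))\ge cr^{n-1}N(x,r)^{\sigma},\qquad\sigma=\sigma(n)>0.
\end{equation}

Finally, let $s_k=(k+100)^{-2}$. If $N(0,s_0)\le N_1$, the theorem follows from \eqref{frost}. Otherwise set $y_0=0$. As long as $(y_k,s_k)$ is not stable, use \eqref{select} to choose $y_{k+1}\in\bar B_{20s_k}(y_k)$ with
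\[N(y_{k+1},s_{k+1})\ge2N(y_k,s_k).\]
These points stay in $B_{1/2}$, where Proposition \ref{mono} gives $N(y,s)\le C_u/s$. So the process stops at a stable pair with $N(y_k,s_k)\ge2^kN_1$. By \eqref{gain},
\[\cH^{n-1}(Z(u)\cap B_1)\ge c\,(k+100)^{-2(n-1)}2^{\sigma k},\]
which is bounded below independently of $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
There is $r_1=r_1(n,D,v)>0$ such that $\cH^n(X_{r_1})\ge\frac12\cH^n(X)$ for all $X\in\cA(n,D,v)$. Indeed, this class is compact, $\cH^n$ converges weakly along its convergent sequences \cite[\S10]{BGP}, almost every point of a limit is regular, and strainers lift.

Let $s=\lambda^{-1/2}$ be small compared with $r_1$, and let $x\in X_{r_1}$. If $u$ had no zero in $B_{3Ls}(x)$, Harnack's inequality for $U$ in a chart at $(x,0)$ would give $e^L\le C(n)$. So for some $L=L(n)\ge1$ there is a zero $z\in B_{3Ls}(x)$. Theorem \ref{nad}, applied to $U$ in a chart of scale $s$ at $(z,0)$, gives
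\[\cH^{n-1}(Z(u)\cap B_{5Ls}(x))\ge c(n)s^{n-1}.\]
By Bishop's inequality, a maximal $10Ls$-separated subset of $X_{r_1}$ has at least $c(n)\cH^n(X)s^{-n}$ points. Summing over these points proves the theorem.
\end{proof}

\begin{thebibliography}{KMS}
\bibitem[BE]{BE} S. Bubeck, R. Eldan, \emph{The entropic barrier: exponential families, log-concave geometry, and self-concordance}, Math. Oper. Res. 44 (2019).
\bibitem[BGP]{BGP} Yu. Burago, M. Gromov, G. Perelman, \emph{A. D. Alexandrov spaces with curvature bounded below}, Russian Math. Surveys 47 (1992).
\bibitem[CR]{CR} P. Caro, K. Rogers, \emph{Global uniqueness for the Calder\'on problem with Lipschitz conductivities}, Forum Math. Pi 4 (2016).
\bibitem[CF]{CF} F. Cavalletti, S. Farinelli, \em{Indeterminacy estimates and the size of nodal sets in singular spaces}, \rm Adv. Math. 389 (2021).
\bibitem[CM]{CM} T. Colding, W. Minicozzi, \emph{Lower bounds for nodal sets of eigenfunctions}, Comm. Math. Phys. 306 (2011).
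\bibitem[DZ1]{DZ1} Q. Deng, X. Zhao, \emph{Failure of strong unique continuation for harmonic functions on RCD spaces}, J. Reine Angew. Math. 795 (2023).
\bibitem[DZ2]{DZ2} Q. Deng, X. Zhao, \emph{Unique continuation problem on RCD spaces. I}, Geom. Dedicata 218 (2024).
\bibitem[DPF]{DPF} N. De Ponti, S. Farinelli, \emph{Indeterminacy estimates, eigenfunctions and lower bounds on Wasserstein distances}, Calc. Var. PDE 61 (2022).
\bibitem[DF]{DF} H. Donnelly, C. Fefferman, \emph{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988).
\bibitem[F]{F} H. Federer, \emph{Geometric measure theory}, Springer, 1969.
\bibitem[HT]{HT} B. Haberman, D. Tataru, \emph{Uniqueness in Calder\'on's problem with Lipschitz conductivities}, Duke Math. J. 162 (2013).
\bibitem[HL]{HL} Q. Han, F.-H. Lin, \emph{On the geometric measure of nodal sets of solutions}, J. Partial Differential Equations 7 (1994).
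\bibitem[HS]{HS} R. Hardt, L. Simon, \emph{Nodal sets for solutions of elliptic equations}, J. Differential Geom. 30 (1989).
\bibitem[HoL]{HoL} S. Honda, J. Lu, \emph{Gel'fand's inverse problem under Ricci curvature bounds}, arXiv:2602.14527.
\bibitem[H]{H} L. H\"ormander, \emph{The analysis of linear partial differential operators II}, Springer, 1983.
\bibitem[KT]{KT} H. Koch, D. Tataru, \emph{Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients}, arXiv:0704.1349.
\bibitem[KMS]{KMS} K. Kuwae, Y. Machigashira, T. Shioya, \emph{Sobolev spaces, Laplacian, and heat kernel on Alexandrov spaces}, Math. Z. 238 (2001).
\bibitem[L1]{L1} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: polynomial upper estimates of the Hausdorff measure}, Ann. of Math. 187 (2018).
\bibitem[L2]{L2} A. Logunov, \emph{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018).
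\bibitem[LPS]{LPS} A. Logunov, L. Priya, A. Sartori, \emph{Almost sharp lower bound for the nodal volume of harmonic functions}, Comm. Pure Appl. Math. 77 (2024).
\bibitem[LV]{LV} L. Lov\'asz, S. Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms 30 (2007).
\bibitem[M]{M} K. Miller, \emph{Nonunique continuation for uniformly parabolic and elliptic equations in self-adjoint divergence form with H\"older continuous coefficients}, Arch. Rational Mech. Anal. 54 (1974).
\bibitem[O]{O} OpenAI, \emph{Power-law violations of Yau's nodal upper bound}, preprint, 2026, github.com/openai/math.
\bibitem[OS]{OS} Y. Otsu, T. Shioya, \emph{The Riemannian structure of Alexandrov spaces}, J. Differential Geom. 39 (1994).
\bibitem[Pe]{Pe} G. Perelman, \emph{DC structure on Alexandrov space}, preprint, 1994.
\bibitem[P1]{P1} A. Petrunin, \emph{Parallel transportation for Alexandrov space with curvature bounded below}, Geom. Funct. Anal. 8 (1998).
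\bibitem[P2]{P2} A. Petrunin, \emph{Alexandrov meets Lott--Villani--Sturm}, M\"unster J. Math. 4 (2011).
\bibitem[Y]{Y} S.-T. Yau, \emph{Problem section}, in Seminar on Differential Geometry, Princeton Univ. Press, 1982.
\bibitem[ZZ1]{ZZ1} H.-C. Zhang, X.-P. Zhu, \emph{Ricci curvature on Alexandrov spaces and rigidity theorems}, Comm. Anal. Geom. 18 (2010).
\bibitem[ZZ2]{ZZ2} H.-C. Zhang, X.-P. Zhu, \emph{Local Li--Yau's estimates on $RCD^*(K,N)$ metric measure spaces}, Calc. Var. PDE 55 (2016).
\end{thebibliography}

\end{document}
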